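\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Dh}{\widehat{\mathbb{D}}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\jf}{\mathfrak{j}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Zc}{\mathcal{Z}}
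\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\uG}{\underline{G}}
\newcommand{\uH}{\underline{H}}
\newcommand{\uZ}{\underline{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bs}{\backslash}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Sd}{\operatorname{Spec}_{\rm d}}

\title[Plancherel theory for locally homogeneous spaces]
{Plancherel theory for pseudo-Riemannian locally homogeneous spaces: Self-adjointness and discrete spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z=G/H$ be a unimodular homogeneous space of a real reductive group, and let $\Gamma\subset G$ act properly discontinuously and freely on $Z$. We construct a joint spectral decomposition of $L^2(\Gamma\bs Z)$ for the center of the enveloping algebra and, if $Z$ is symmetric, for all invariant differential operators. In particular, for reductive $H$ the pseudo-Riemannian Laplacian of $\Gamma\bs Z$ is essentially self-adjoint. This answers a question of Kassel and Kobayashi.

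If $H$ is algebraic and $\hf^\perp$ contains a non-empty open set of elliptic elements, we show that $\Gamma\bs Z$ has infinite discrete spectrum. No sharpness, finite generation or compactness is required of $\Gamma$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a real reductive group and $Z=G/H$ a homogeneous space with an invariant measure. A discrete subgroup $\Gamma\subset G$ is called a \emph{discontinuous group} for $Z$ if it acts properly discontinuously and freely. Then $Z_\Gamma=\Gamma\bs Z$ is a manifold, and every invariant differential operator $D$ on $Z$ descends to an operator $D_\Gamma$ on $Z_\Gamma$. If $H$ is reductive, then $Z_\Gamma$ is pseudo-Riemannian, and its Laplacian is induced by the Casimir element $\Omega$.

The aim of this paper is to set up the spectral theory of these operators for arbitrary $\Gamma$. For non-compact $H$ the usual tools are missing: $\Omega_\Gamma$ is in general neither elliptic nor semibounded, and $G$ does not act on $Z_\Gamma$. Kassel and Kobayashi have asked whether $\Omega_\Gamma$ is essentially self-adjoint, whether functions on $Z_\Gamma$ can be expanded in joint eigenfunctions, and whether square integrable eigenfunctions exist. See \cite{KK2,KK3} and \cite[Sect.~5]{Ko}.

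Let $\D$ be the image of the center $\Zc(\gf)$ of the enveloping algebra or, if $Z$ is symmetric, the algebra of all invariant differential operators. Let $\Dh$ be its set of Hermitian characters. Our main result (Theorem \ref{thm main}) provides, for every discontinuous group $\Gamma$, a projection valued measure $E_\Gamma$ on $\Dh$ such that
\begin{equation}\label{intro1}
\overline{D_\Gamma|_{C_c^\infty(Z_\Gamma)}}=\int_{\Dh}\chi(D)\ dE_\Gamma(\chi)\qquad(D\in\D).
\end{equation}
Thus all formally self-adjoint operators in $\D$, and in particular the Laplacian, are essentially self-adjoint on $Z_\Gamma$. The expansion in joint eigendistributions follows (Corollary \ref{cor expansion}).

For $\Gamma=\{1\}$ and $Z$ symmetric, essential self-adjointness is due to van den Ban \cite{vdB}. Kassel and Kobayashi \cite{KK2} proved essential self-adjointness of the Laplacian for standard quotients: there $\Gamma$ lies in a reductive subgroup $L$ that acts properly on $Z$, and $Z_\C$ is assumed to be $L_\C$-spherical. Compact standard quotients are studied further by Mehdi and Olbrich \cite{MO}. These works rest on the representation theory of $L$, which is not available for a Zariski dense $\Gamma$. To our knowledge the question was open even for general compact anti-de Sitter $3$-manifolds.

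The proof has a parallel in the work of Delorme, Kn\"{o}p, Kr\"otz and Schlichtkrull on Bernstein morphisms \cite{DKKS}. They carry the Plancherel decomposition of a real spherical space over to a boundary degeneration by matching test functions on the two spaces, with the error controlled by an a priori bound and a spectral gap. Elliptic elements of $\hf^\perp$ then force the existence of discrete spectrum, a step that we adapt in Theorem \ref{thm elliptic}. Here $Z_\Gamma$ plays the role of the second space, and the matching is $\phi\mapsto\phi^\Gamma=\sum_{\gamma}\phi(\gamma^{-1}\,\cdot\,)$. Our a priori bound is
\begin{equation}\label{intro2}
|\la\phi^\Gamma,\psi^\Gamma\ra_{L^2(Z_\Gamma)}|\le\|\phi\|_{L^1(Z)}\,\|\psi^\Gamma\|_\infty .
\end{equation}
We apply it with $\psi$ fixed, after moving all operators onto $\phi$ by symmetry. In this way $L^1(Z)$ controls $L^2(Z_\Gamma)$, and no counting of $\Gamma$-orbits is needed.

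The operators in question are functions of $\Omega$, which preserve compact supports on $K$-finite functions. The use of finite propagation speed for such purposes goes back to Chernoff \cite{C} and Cheeger--Gromov--Taylor \cite{CGT}. The passage from $L^1$ to $L^2$ is a form of the Krein--Lax lemma on symmetrizable operators \cite{L}. Our isolation of single eigenvalues by multipliers is similar in spirit to \cite{BLZZ}.

Now let $H$ be algebraic and let $\D$ be the image of $\Zc(\gf)$. We exhibit an open set $\Rc\subset\Dh$, independent of $\Gamma$, on which $E_\Gamma$ is purely atomic. The eigenspaces for $\chi\in\Rc$ are generated by Poincar\'e series of discrete series of $Z$ (Theorem \ref{thm poincare}). From this we deduce, for every $\Gamma$ and $\dim Z>0$,
\begin{equation}\label{intro3}
\operatorname{int}\hf^\perp_{\rm ell}\neq\emptyset\quad\Rightarrow\quad\Sd(Z_\Gamma)\ \text{is infinite},
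\end{equation}
see Theorem \ref{thm elliptic}. Here $\Sd(Z_\Gamma)$ is the set of joint $L^2$-eigenvalues.

For $\Gamma=\{1\}$ the existence of discrete spectrum under this condition is \cite[Th.~12.1]{DKKS} for real spherical $Z$, and is due to Harris and Oshima \cite{HO} in general. For symmetric $Z$, Kassel and Kobayashi \cite{KK1} obtained infinite discrete spectrum for \emph{sharp} groups, which satisfy a quantitative form of properness. Cocompact groups are sharp \cite{KT}. Kannaka \cite{Ka} extended their method to certain non-sharp groups, and also showed that orbit counting functions can grow arbitrarily fast. Thus \eqref{intro3} removes both the sharpness of $\Gamma$ and the symmetry of $Z$. We make no assertion about the spectral type of $E_\Gamma$ outside $\Rc$.

\section{Notions and Generalities}

\subsection{Invariant operators}
Let $\uG$ be a connected reductive group over $\R$ and $G$ an open subgroup of $\uG(\R)$. Fix a maximal compact subgroup $K$ with Cartan decomposition $\gf=\kf\oplus\pf$. Fix also an invariant symmetric form $\kappa$ for which this sum is orthogonal, and which is negative definite on $\kf$ and positive definite on $\pf$. We use $\kappa$ to identify $\gf^*$ with $\gf$. With orthonormal bases $(U_i)$ of $(\kf,-\kappa)$ and $(V_j)$ of $(\pf,\kappa)$ put
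$$\Omega=\sum V_j^2-\sum U_i^2,\qquad\Delta=-\sum V_j^2-\sum U_i^2 .$$
Then $\Omega\in\Zc(\gf)$, and $\Delta$ commutes with $K$. If $-\sum U_i^2$ acts on $\tau\in\widehat K$ by $c_\tau\ge0$, then
\begin{equation}\label{casimir}
\Omega=2c_\tau-\Delta\qquad\text{on $\tau$-isotypic vectors.}
\end{equation}
We write $*$ for the antilinear anti-involution of $\U(\gf)$ with $Y^*=-Y$ for $Y\in\gf$.

Let $H\subset G$ be a closed unimodular subgroup, $Z=G/H$ and $z_0=eH$. Fix an invariant measure on $Z$. The left regular action on functions on $Z$ or $G$ is denoted by $L$, and for $z\in\Zc(\gf)$ we often write $z$ in place of $L(z)$. The algebra $\D(Z)$ of invariant differential operators carries the formal adjoint $*$, and $L(z)^*=L(z^*)$.

Throughout, $\D\subset\D(Z)$ is a commutative $*$-subalgebra which contains $L(\Zc(\gf))$ and is finitely generated as a module over it. The choice $\D=L(\Zc(\gf))$ is always allowed. Let $\Dh$ be the set of characters $\chi$ of $\D$ with $\chi(D^*)=\overline{\chi(D)}$. A choice of Hermitian generators $D_1,\dots,D_m$ of $\D$ identifies $\Dh$ with a closed subset of $\R^m$.

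The letter $\Fc$ denotes a finite subset of $\widehat K$, and a subscript $\Fc$ denotes the sum of the corresponding isotypic components for $L$. We set
$$\Sc_\Fc=C_c^\infty(Z)_\Fc,\qquad\Sc=\bigcup_\Fc\Sc_\Fc .$$
The space $\Sc$ is dense in $C_c^\infty(Z)$, and each $\Sc_\Fc$ is stable under $\D$.

\subsection{Multipliers}
For $w\in\C$ let $\ell(w)=|\re\sqrt w|$. Since $2\ell(w)^2=|w|+\re w$, we have
\begin{equation}\label{subadd}
\ell(w+w')^2\le\ell(w)^2+\ell(w')^2 .
\end{equation}
Let $\Pc$ be the algebra of entire functions $\alpha$ for which there is $r>0$ with
\begin{equation}\label{PW}
|\alpha(w)|\le C_N(1+|w|)^{-N}e^{r\ell(w)}\qquad(w\in\C,\ N\ge0).
\end{equation}
It is stable under translations, multiplication by polynomials, division by $w-w_0$ when $\alpha(w_0)=0$, and $\alpha\mapsto\alpha^*$, where $\alpha^*(w)=\overline{\alpha(\bar w)}$. Fix an even function $\beta_0\in C_c^\infty(\R)$ with $\beta_0\ge0$ and $\int\beta_0=1$, and put
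$$a(w)=\int_\R\beta_0(t)\cosh(t\sqrt w)\,dt,\qquad a_\epsilon(w)=a(\epsilon^2w)\quad(0<\epsilon\le1).$$
Then $a=a^*\in\Pc$ and $a(0)=1$. On $[0,\infty)$ the function $a$ increases strictly to $\infty$, and
\begin{equation}\label{a bound}
|a(w)|\le a(\ell(w)^2).
\end{equation}

On $G$, the operator $L(\Delta)$ is the Laplacian of a right invariant, hence complete, Riemannian metric. Let $u_t=\cos(t\sqrt{L(\Delta)})\delta_e$. This distribution is supported in the ball of radius $|t|$. It commutes with $K$ and $\Delta$ under convolution, and $\partial_t^2u_t=-\Delta*u_t$.

Let $\alpha\in\Pc$ and $\tau\in\widehat K$. By \eqref{subadd}, \eqref{PW} and the Paley--Wiener theorem,
$$\alpha(2c_\tau-s^2)=\int_\R\beta(t)\cos(ts)\,dt$$
with $\beta$ even, smooth and supported in $[-r,r]$. Then $k_{\alpha,\tau}=\int\beta(t)u_t\,dt$ is a smooth function supported in the ball of radius $r$, see \cite{CGT}. We define $\alpha(\Omega)$ on $K$-finite locally integrable functions on $Z$ or $G$ by letting it act as $L(k_{\alpha,\tau})$ on the $\tau$-component.

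\begin{lemma}\label{lemma mult}
Let $\alpha\in\Pc$ and $\phi,\psi\in\Sc$.
\begin{enumerate}
\item The operator $\alpha(\Omega)$ preserves $\Sc_\Fc$ and commutes with $\D$. On $\Sc$ the assignment $\alpha\mapsto\alpha(\Omega)$ is an algebra homomorphism, and $(w\alpha)(\Omega)=\Omega\,\alpha(\Omega)$.
\item\label{m2} $\la\alpha(\Omega)\phi,L(g)\psi\ra_{L^2(Z)}=\la\phi,L(g)\alpha^*(\Omega)\psi\ra_{L^2(Z)}$ for all $g\in G$.
\item\label{m3} For $z\in\Zc(\gf)$, the operator $z\alpha(\Omega)$ acts on each isotypic component as $L(k)$ with some $k\in C_c^\infty(G)$. In particular it is bounded on $L^1(Z)_\Fc$ and on $L^\infty(Z)_\Fc$.
\item\label{m4} If $F\in C^\infty(G)_\Fc$ and $\Omega F=wF$, then $\alpha(\Omega)F=\alpha(w)F$.
\item\label{m5} As $\epsilon\to0$ we have $a_\epsilon(\Omega)\phi\to\phi$ in $L^2(Z)$, with supports in a fixed compact set.
\end{enumerate}
\end{lemma}

\begin{proof}
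On the smooth vectors of a unitary representation, $\Delta$ and $\Omega$ are essentially self-adjoint \cite{NS}. Let $\bar\Delta$ and $\bar\Omega$ be their closures in $L^2(Z)$. For a smooth vector $v$, the curve $L(u_t)v$ solves the wave equation for $\bar\Delta$ with initial data $(v,0)$. Hence $L(u_t)=\cos(t\sqrt{\bar\Delta})$. By \eqref{casimir}, $\alpha(\Omega)$ therefore agrees on $\Sc$ with the operator $\alpha(\bar\Omega)$ of the spectral theorem. The latter commutes with $L(G)$, and left convolutions commute with $\D$. This gives (1) and (2).

For (3) take $k=z*k_{\alpha,\tau}$. In (4) we may assume that $F$ is $\tau$-isotypic, so that $\Delta F=s^2F$ with $w=2c_\tau-s^2$. Then $\partial_t^2L(u_t)F=-s^2L(u_t)F$, and so $L(u_t)F=\cos(ts)F$.

For (5), the functions $a_\epsilon$ satisfy \eqref{PW} with a common $r$. They tend to $1$ pointwise and boundedly on $(-\infty,2c_\tau]$, which contains the spectrum of $\bar\Omega$ on the $\tau$-component.
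\end{proof}

\section{The a priori bound}

In this section we move the multipliers from $Z$ to the quotient. From now on $\Gamma$ is an arbitrary discontinuous group for $Z$.

\subsection{Matching of functions}
We give $Z_\Gamma$ the measure for which $Z\to Z_\Gamma$ is locally measure preserving, and we regard functions on $Z_\Gamma$ as $\Gamma$-invariant functions on $Z$. The map
$$\phi\mapsto\phi^\Gamma=\sum_{\gamma\in\Gamma}L(\gamma)\phi$$
is a continuous surjection $C_c^\infty(Z)\to C_c^\infty(Z_\Gamma)$, and $(D\phi)^\Gamma=D_\Gamma\phi^\Gamma$ for $D\in\D(Z)$. It extends to a contraction $L^1(Z)\to L^1(Z_\Gamma)$. It is $L^2$-continuous on the functions supported in a fixed compact set.

For $\phi,\psi\in C_c^\infty(Z)$ put
\begin{equation}\label{form}
\la\phi,\psi\ra_\Gamma:=\la\phi^\Gamma,\psi^\Gamma\ra_{L^2(Z_\Gamma)}=\int_Z\phi\,\overline{\psi^\Gamma}=\sum_{\gamma\in\Gamma}\la\phi,L(\gamma)\psi\ra_{L^2(Z)} .
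\end{equation}
The last sum is finite, and the integral yields \eqref{intro2}. Note that $\|\psi^\Gamma\|_\infty<\infty$, since $\psi^\Gamma$ has compact support in $Z_\Gamma$. By Lemma \ref{lemma mult}\eqref{m2} and \eqref{form},
\begin{equation}\label{symmetric}
\la D\alpha(\Omega)\phi,\psi\ra_\Gamma=\la\phi,D^*\alpha^*(\Omega)\psi\ra_\Gamma\qquad(\phi,\psi\in\Sc,\ D\in\D,\ \alpha\in\Pc).
\end{equation}

Let $\Hc_\Fc$ be the closure of $\Sc_\Fc^\Gamma$ in $L^2(Z_\Gamma)$. These spaces increase with $\Fc$, and their union is dense. In general they are not orthogonal for disjoint sets $\Fc$, as $K$ does not act on $Z_\Gamma$.

\subsection{Transfer of operators}

\begin{lemma}\label{lemma transfer}
Let $T:\Sc_\Fc\to\Sc_\Fc$ be linear and symmetric for $\la\cdot,\cdot\ra_\Gamma$. Suppose that $\limsup_n\|T^n\phi\|_{L^1(Z)}^{1/n}\le M$ for all $\phi\in\Sc_\Fc$. Then $\|T\phi\|_\Gamma\le M\|\phi\|_\Gamma$ for all $\phi\in\Sc_\Fc$.
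\end{lemma}

\begin{proof}
Let $b_n=\|T^n\phi\|_\Gamma^2$. By symmetry and Cauchy--Schwarz, $b_n^2\le b_{n-1}b_{n+1}$. We may assume $b_1>0$. Then all $b_n$ are positive, and $b_n\ge b_0(b_1/b_0)^n$. On the other hand, \eqref{intro2} gives
$$b_n=\la T^{2n}\phi,\phi\ra_\Gamma\le\|T^{2n}\phi\|_{L^1(Z)}\,\|\phi^\Gamma\|_\infty .$$
Taking $n$-th roots, we obtain $b_1/b_0\le M^2$.
\end{proof}

\begin{prop}\label{prop bounded}
For $D\in\D$ and $\alpha\in\Pc$ there is a bounded operator $A(D,\alpha)$ on $\Hc_\Fc$ with
$$A(D,\alpha)\phi^\Gamma=(D\alpha(\Omega)\phi)^\Gamma\qquad(\phi\in\Sc_\Fc).$$
If $z=z^*\in\Zc(\gf)$ and $\alpha=\alpha^*$, then $\|A(z,\alpha)\|$ is at most the spectral radius of $z\alpha(\Omega)$ on $L^1(Z)_\Fc$.
\end{prop}

\begin{proof}
By bilinearity we may assume that $D=D^*$ and $\alpha=\alpha^*$. Then $T=D\alpha(\Omega)$ is symmetric by \eqref{symmetric}. For $D=z$ both assertions follow from Lemma \ref{lemma mult}\eqref{m3} and Lemma \ref{lemma transfer}.

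In general $D$ satisfies an equation $D^d=\sum_{j<d}z_jD^j$ with $z_j\in\Zc(\gf)$. Hence
$$T^{n+d}\phi=\sum_{j<d}z_j\,\alpha^{d-j}(\Omega)\,T^{n+j}\phi .$$
The coefficients $z_j\alpha^{d-j}(\Omega)$ are bounded on $L^1(Z)_\Fc$. Thus $\|T^n\phi\|_{L^1(Z)}$ grows at most exponentially, at a rate independent of $\phi$, and Lemma \ref{lemma transfer} applies.
\end{proof}

\section{Induced spectral measures}

We first diagonalize the operators of Proposition \ref{prop bounded} on each $\Hc_\Fc$, and then assemble the results.

\begin{theorem}[Joint spectral decomposition]\label{thm main}
Let $\Gamma$ be a discontinuous group for $Z$. There is a unique projection valued measure $E_\Gamma$ on $\Dh$, acting in $L^2(Z_\Gamma)$, such that \eqref{intro1} holds. In particular, $D_\Gamma$ is essentially self-adjoint on $C_c^\infty(Z_\Gamma)$ whenever $D=D^*\in\D$.
\end{theorem}

\subsection{A finite set of $K$-types}

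\begin{lemma}\label{lemma local}
There is a projection valued measure $E_\Fc$ on $\Dh$, acting in $\Hc_\Fc$, such that
\begin{equation}\label{diagonal}
A(D,\alpha)=\int_{\Dh}\chi(D)\,\alpha(\chi(\Omega))\ dE_\Fc(\chi)\qquad(D\in\D,\ \alpha\in\Pc).
\end{equation}
For each $D\in\D$, the operator $\widetilde D=\int\chi(D)\,dE_\Fc$ is the closure of $D_\Gamma|_{\Sc_\Fc^\Gamma}$.
\end{lemma}

\begin{proof}
We have $A(D,\alpha)A(D',\alpha')=A(DD',\alpha\alpha')$ and $A(D,\alpha)^*=A(D^*,\alpha^*)$. Hence the closed span of these operators is a commutative $C^*$-algebra $\mathfrak A$. By Lemma \ref{lemma mult}\eqref{m5},
\begin{equation}\label{approx}
A(D,a_\epsilon)\phi^\Gamma\to D_\Gamma\phi^\Gamma\qquad(\epsilon\to0,\ \phi\in\Sc_\Fc).
\end{equation}
In particular $\mathfrak A$ acts non-degenerately.

Let $\omega$ be a character of $\mathfrak A$, and write $\omega(D,\alpha)$ for its value on $A(D,\alpha)$. Since $\omega(D,\alpha)^2=\omega(D^2,\alpha)\,\omega(1,\alpha)$, there is $\alpha_0$ with $\omega(1,\alpha_0)\neq0$. Put $\chi(D)=\omega(D,\alpha_0)/\omega(1,\alpha_0)$. Computing $\omega(D,\alpha\alpha_0)$ in two ways gives
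$$\omega(D,\alpha)=\chi(D)\,\omega(1,\alpha)\qquad(D\in\D,\ \alpha\in\Pc).$$
It follows that $\chi\in\Dh$, and that $\chi$ depends continuously on $\omega$.

If $\alpha(\chi(\Omega))=0$, then $\alpha=(w-\chi(\Omega))\alpha_1$ with $\alpha_1\in\Pc$, and so $\omega(1,\alpha)=\omega(\Omega-\chi(\Omega),\alpha_1)=0$. Thus the non-zero multiplicative functional $\omega(1,\cdot)$ is proportional to evaluation at $\chi(\Omega)$, and hence equal to it. Let $E_\Fc$ be the image of the spectral measure of $\mathfrak A$ under $\omega\mapsto\chi$. Then \eqref{diagonal} holds.

By \eqref{diagonal}, $A(1,\alpha)$ maps $\Hc_\Fc$ into the domain of $\widetilde D$, and $\widetilde DA(1,\alpha)=A(D,\alpha)$. As $\widetilde D$ is closed, \eqref{approx} shows that it extends $D_\Gamma|_{\Sc_\Fc^\Gamma}$.

It remains to see that $\Sc_\Fc^\Gamma$ is a core. Let $v$ be in the domain of $\widetilde D$. Since $A(1,a)$ is bounded, $\chi(\Omega)$ is bounded above on $\supp E_\Fc$. By \eqref{a bound} and dominated convergence, $A(1,a_\epsilon)v\to v$ in the graph norm of $\widetilde D$. Next choose $\phi_n\in\Sc_\Fc$ with $\phi_n^\Gamma\to v$. Since $A(D,a_\epsilon)$ is bounded, the elements $A(1,a_\epsilon)\phi_n^\Gamma$ of $\Sc_\Fc^\Gamma$ converge to $A(1,a_\epsilon)v$ in the graph norm.
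\end{proof}

\subsection{Proof of Theorem \ref{thm main}}
Since $\Sc$ is dense in $C_c^\infty(Z)$, the restrictions of $D_\Gamma$ to $\Sc^\Gamma$ and to $C_c^\infty(Z_\Gamma)$ have the same closure $\bar D$.

Let $D=D^*$. By Lemma \ref{lemma local}, $(D_\Gamma\pm i)\Sc_\Fc^\Gamma$ is dense in $\Hc_\Fc$. The union of the $\Hc_\Fc$ is dense, so $\bar D$ is self-adjoint. Its resolvents $(\bar D\pm i)^{-1}$ preserve $\Hc_\Fc$ and agree there with those of $\widetilde D$.

It follows that the resolvents of $\bar D_1,\dots,\bar D_m$ commute. Let $E_\Gamma$ be their joint spectral measure on $\R^m$. It is reduced by each $\Hc_\Fc$ and restricts there to $E_\Fc$. Hence it is carried by $\Dh$.

Now let $D\in\D$ be arbitrary. The orthogonal projections onto the $\Hc_\Fc$ commute with $E_\Gamma$ and converge strongly to the identity. Together with Lemma \ref{lemma local}, this shows that $\Sc^\Gamma$ is a core for $\int\chi(D)\,dE_\Gamma$, which is \eqref{intro1}. Uniqueness holds because \eqref{intro1} forces $E_\Gamma$ to be the joint spectral measure of $\bar D_1,\dots,\bar D_m$.\qed

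\begin{rmk}\label{rmk eigen}
By \eqref{intro1}, $\bar D$ is the adjoint of $D^*_\Gamma|_{C_c^\infty(Z_\Gamma)}$. Hence the range of $E_\Gamma(\{\chi\})$ is
$$L^2(Z_\Gamma)_\chi=\{f\in L^2(Z_\Gamma)\mid D_\Gamma f=\chi(D)f\ \text{as distributions, for all }D\in\D\}.$$
Thus $\Sd(Z_\Gamma)$ is the set of atoms of $E_\Gamma$.
\end{rmk}

\begin{cor}[Eigenfunction expansion]\label{cor expansion}
There are a measure $\mu$ on $\Dh$ and continuous positive semidefinite Hermitian forms $\mathsf H_\chi$ on $C_c^\infty(Z_\Gamma)$ such that
$$\la f,f'\ra=\int_{\Dh}\mathsf H_\chi(f,f')\ d\mu(\chi),\qquad\mathsf H_\chi(D_\Gamma f,f')=\chi(D)\,\mathsf H_\chi(f,f')$$
for all test functions $f,f'$ and all $D\in\D$.
\end{cor}

\begin{proof}
Write $L^2(Z_\Gamma)=\int^\oplus\mathcal K_\chi\,d\mu(\chi)$ according to $E_\Gamma$. The inclusion of $C_c^\infty(Z_\Gamma)$ factors through a Hilbert--Schmidt map from a weighted Sobolev space. By the Gelfand--Kostyuchenko theorem \cite[Sect.~1]{B}, it is therefore given by continuous maps $f\mapsto f_\chi\in\mathcal K_\chi$. Put $\mathsf H_\chi(f,f')=\la f_\chi,f'_\chi\ra$. By \eqref{intro1} and separability, the second identity holds outside one null set, on which we put $\mathsf H_\chi=0$.
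\end{proof}

\section{The spectral gap}

The goal of this section is to isolate certain characters by multipliers acting on $L^1(Z)$. The group $\Gamma$ plays no role here.

In this and the next two sections we take $\D=L(\Zc(\gf))$ and assume that $H$ is \emph{algebraic}, that is, open in $G\cap\uH$ for an algebraic $\R$-subgroup $\uH\subset\uG$. Since $H$ is unimodular, $\uZ=\uG/\uH$ is quasi-affine \cite[Sect.~12]{DKKS}. For reductive $H$ it is affine.

\subsection{Infinitesimal characters}
Fix a maximal torus and a Borel subgroup of $\uG(\C)$. Let $\jf$ be the real span of the cocharacters of the torus, $\W$ the Weyl group, and $\rho$ the half sum of the positive roots. The form $\kappa$ induces an inner product $(\cdot,\cdot)$ on $\jf^*$, which we extend bilinearly to $\jf_\C^*$. For a subspace $\bfr\subset\jf^*$ we denote the orthogonal projection to $\bfr_\C$ by $\lambda\mapsto\lambda_\bfr$.

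We identify $\Zc(\gf)$ with $\C[\jf_\C^*]^\W$ by the Harish-Chandra isomorphism, so that $\Omega(\lambda)=(\lambda,\lambda)-(\rho,\rho)$. We say that $\lambda$ \emph{represents} the character $z\mapsto z(\lambda)$.

The highest weights of $\C[\uZ]$ form a monoid. Let $\jf_Z^*\subset\jf^*$ be its real span. If $z$ vanishes on $\rho+\jf_{Z,\C}^*$, then $L(z)$ annihilates $\C[\uZ]$, and hence $L(z)=0$ as $\uZ$ is quasi-affine. Therefore every character of $\D$ has a representative in $\rho+\jf_{Z,\C}^*$.

\subsection{Bounded eigenfunctions}
Let $\mathsf B_\Fc$ be the set of characters of $\D$, not necessarily Hermitian, which are the infinitesimal character of an irreducible Harish-Chandra module that has bounded matrix coefficients and contains a $K$-type from $\Fc$.

\begin{lemma}\label{lemma tubes}
There are $R>0$ and a finite $\W$-stable set $\Bc$ of subspaces of $\jf^*$, depending only on $G$, with the following property. For each $\Fc$ there are finitely many pairs $(\mu,\bfr)$, with $\bfr\in\Bc$ and $\mu\in\jf^*$ orthogonal to $\bfr$, such that every representative of every element of $\mathsf B_\Fc$ lies in one of the tubes
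$$\mathcal T(\mu,\bfr)=\{\mu+\nu\mid\nu\in\bfr_\C,\ |\re\nu|\le R\}.$$
\end{lemma}

\begin{proof}
We use the Langlands classification \cite[Ch.~5]{W}. An irreducible module is the Langlands quotient attached to a parabolic subgroup $P=MAN$, a tempered representation $\sigma$ of $M$, and $\nu\in\af_\C^*$ with $\re\nu$ in the open positive chamber. It has a matrix coefficient which is asymptotic to a non-zero multiple of $e^{t(\nu-\rho_P)(X)}$ along $\exp(tX)$, for $X$ in that chamber. If the coefficient is bounded, we take $X$ dual to $\re\nu$ and find $|\re\nu|\le|\rho_P|$.

Further, $\sigma$ is a summand of a representation that is unitarily induced from a discrete series representation. So our module is a subquotient of $\operatorname{Ind}_{M_1A_1N_1}^G(\delta\otimes e^{\nu_1})$, with $\delta$ in the discrete series of $M_1$ and $|\re\nu_1|=|\re\nu|$. Its infinitesimal character is represented by $\mu_\delta+\nu_1$, where $\mu_\delta$ is the infinitesimal character of $\delta$. After the corresponding Cartan subalgebra is conjugated to $\jf_\C$, the element $\mu_\delta$ is real and orthogonal to $\af_1^*$.

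Let $\Bc$ consist of the $\W$-conjugates of the finitely many spaces $\af_1^*$ that arise. By Frobenius reciprocity, $\delta$ contains a $(K\cap M_1)$-type of a member of $\Fc$. By Harish-Chandra's finiteness theorem, only finitely many discrete series representations do so \cite[Ch.~7]{W}.
\end{proof}

A \emph{real multiplier} is an expression $T=z\alpha(\Omega)$ with $z=z^*\in\Zc(\gf)$ and $\alpha=\alpha^*\in\Pc$. For a character $\chi$ of $\D$ we put $T(\chi)=\chi(z)\alpha(\chi(\Omega))$. Products of real multipliers are real multipliers.

For $\nu=x+iy$ with $|x|\le R$ we have
\begin{equation}\label{tube est}
\ell((\nu,\nu))\le R,\qquad|(\nu,\nu)|\ge|y|^2-R^2 .
\end{equation}
Together with \eqref{subadd} and \eqref{PW}, this shows that $z\alpha(\Omega)$ is bounded, as a function of $\lambda$, on each tube. In particular every real multiplier is bounded on $\mathsf B_\Fc$.

\begin{lemma}\label{lemma boundary}
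Let $T$ be a real multiplier. Every non-zero boundary point of the spectrum of $T$ on $L^1(Z)_\Fc$ has the form $\overline{T(\chi)}$ with $\chi\in\mathsf B_\Fc$. In particular, the spectral radius of $T$ is at most $\sup_{\mathsf B_\Fc}|T|$.
\end{lemma}

\begin{proof}
Let $\bar\zeta\neq0$ be such a point. For the sesquilinear pairing, the adjoint of $T$ is $T$ acting on $L^\infty(Z)_\Fc$. So $\zeta$ is a boundary point of the spectrum of that operator, and hence an approximate eigenvalue.

Choose unit vectors $f_n\in L^\infty(Z)_\Fc$ with $(T-\zeta)f_n\to0$, and replace $f_n$ by $\zeta^{-1}Tf_n$. We still have $(T-\zeta)f_n\to0$ and $\|f_n\|_\infty\to1$. By Lemma \ref{lemma mult}\eqref{m3}, the $f_n$ are now smooth, and $\sup_n\|L(u)f_n\|_\infty<\infty$ for each $u\in\U(\gf)$.

Choose $x_n\in Z$ with $|f_n(x_n)|\ge\frac12$, and put $F_n(g)=f_n(g\cdot x_n)$. By Arzel\`a--Ascoli, a subsequence converges in $C^\infty(G)$. The limit is a non-zero element of
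$$\mathcal E=\{F\in C^\infty(G)_\Fc\mid F\text{ is bounded},\ TF=\zeta F,\ \ker(\Zc(\gf)\to\D)\cdot F=0\}.$$
This is a right invariant Banach space in the supremum norm. Since $F=\zeta^{-1}TF$, we have $\|L(u)F\|_\infty\le C_u\|F\|_\infty$ on $\mathcal E$. In particular $\Zc(\gf)$ acts on $\mathcal E$ by bounded operators.

Let $z_1,\dots,z_l$ generate $\Zc(\gf)$. The operator $z_1$ has an approximate eigenvalue on $\mathcal E$. Translate the approximate eigenvectors on the right so that $|F_n(e)|\ge\frac12$, and pass to a limit as above. This gives a true eigenvector in $\mathcal E$. Replace $\mathcal E$ by the eigenspace and repeat with $z_2,\dots,z_l$. We end with $0\neq F\in\mathcal E$ on which $\Zc(\gf)$ acts by a character $\chi$ of $\D$. By Lemma \ref{lemma mult}\eqref{m4}, $\zeta=T(\chi)$.

Finally, $F$ is a $K$-finite and $\Zc(\gf)$-finite smooth vector in the isometric representation $L$ on bounded uniformly continuous functions. It therefore generates a Harish-Chandra module with bounded matrix coefficients. Any irreducible quotient of this module shows that $\chi\in\mathsf B_\Fc$.
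\end{proof}

\subsection{Remote characters}
Let $\Bc_Z$ be the set of $\bfr\in\Bc$ which are not orthogonal to $\jf_Z^*$.

\begin{definition}\label{def remote}
A character $\chi\in\Dh$ is \emph{remote} if each of its representatives $\lambda\in\rho+\jf_{Z,\C}^*$ satisfies
$$\re(\lambda_\bfr,\lambda_\bfr)>R^2\qquad\text{for all }\bfr\in\Bc_Z .$$
We denote the set of remote characters by $\Rc$.
\end{definition}

The set $\Rc$ is open in $\Dh$, because $\jf_\C^*\to\jf_\C^*/\W$ is a closed map. For real $\lambda$ the condition says that $\lambda$ has distance more than $R$ from each of the subspaces $\bfr^\perp$, $\bfr\in\Bc_Z$.

\begin{prop}\label{prop peak}
Let $\chi\in\Rc$. For each $\Fc$ there is a real multiplier $T$ with
$$T(\chi)=1,\qquad|T|\le\tfrac12\ \text{ on }\mathsf B_\Fc\setminus\{\chi\}.$$
\end{prop}

\begin{proof}
Every element of $\mathsf B_\Fc$ has a representative in $\mathcal T(\mu,\bfr)\cap\mathcal A(\mu,\bfr)$ for one of the pairs of Lemma \ref{lemma tubes}, where
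$$\mathcal A(\mu,\bfr)=(\mu+\bfr_\C)\cap(\rho+\jf_{Z,\C}^*).$$
We divide the pairs into three types.

(a) The affine space $\mathcal A(\mu,\bfr)$ contains no representative of $\chi$. There is $p\in\Zc(\gf)$ which vanishes on all affine spaces of this type and has $\chi(p)=1$. Replacing $p$ by $pp^*$, we may assume $p=p^*$.

(b) The space $\mathcal A(\mu,\bfr)$ contains a representative of $\chi$, and $\bfr\perp\jf_Z^*$. Then $\bfr\cap\jf_Z^*=0$, so this representative is the only point of $\mathcal A(\mu,\bfr)$.

(c) The space $\mathcal A(\mu,\bfr)$ contains a representative $\lambda$ of $\chi$, and $\bfr\in\Bc_Z$. Put $w_\mu=(\mu,\mu)-(\rho,\rho)$. Then $\chi(\Omega)-w_\mu=(\lambda_\bfr,\lambda_\bfr)$. This number is real, and it exceeds $R^2$ because $\chi$ is remote.

Choose a real number $w_0<\chi(\Omega)-R^2$ such that $w_0\ge w_\mu$ for all pairs of type (c), and put
$$\alpha(w)=\frac{a(w-w_0)}{a(\chi(\Omega)-w_0)} .$$
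Then $\alpha=\alpha^*\in\Pc$ and $\alpha(\chi(\Omega))=1$. For a point $\mu+\nu$ in a tube of type (c) we have
$$\Omega(\mu+\nu)-w_0=(\nu,\nu)+(w_\mu-w_0),\qquad w_\mu-w_0\le0 .$$
By \eqref{subadd} and \eqref{tube est}, the value of $\ell$ at this number is at most $R$. Hence \eqref{a bound} gives, on all tubes of type (c),
$$|\alpha(\Omega)|\le\frac{a(R^2)}{a(\chi(\Omega)-w_0)}<1 .$$
Since $p\,\alpha(\Omega)$ is bounded on the tubes, $T=p\,\alpha^n(\Omega)$ has the required properties for large $n$.
\end{proof}

\section{Poincar\'e series}

We now combine the spectral gap with the a priori bound. Let $E$ denote the measure $E_\Gamma$ for $\Gamma=\{1\}$. Thus $E(\{\chi\})$ is the projection onto the discrete series of $Z$ with infinitesimal character $\chi$.

\begin{theorem}[Remote spectrum]\label{thm poincare}
Let $\Gamma$ be a discontinuous group for $Z$.
\begin{enumerate}
\item The restriction of $E_\Gamma$ to $\Rc$ is purely atomic.
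\item For $\chi\in\Rc$ and $\phi\in\Sc$, the function $E(\{\chi\})\phi$ lies in $L^1(Z)$, and
\begin{equation}\label{poincare}
E_\Gamma(\{\chi\})\,\phi^\Gamma=\big(E(\{\chi\})\phi\big)^\Gamma .
\end{equation}
\end{enumerate}
In particular, the Poincar\'e series on the right of \eqref{poincare} are square integrable and form a dense subspace of $L^2(Z_\Gamma)_\chi$. Moreover $\Sd(Z_\Gamma)\cap\Rc\subset\Sd(Z)$.
\end{theorem}

\begin{proof}
By \eqref{diagonal}, Proposition \ref{prop bounded} and Lemma \ref{lemma boundary}, every real multiplier $T'$ satisfies
\begin{equation}\label{sup}
\sup_{\supp E_\Fc}|T'|\le\sup_{\mathsf B_\Fc}|T'| .
\end{equation}
Fix $\chi\in\Rc$ and $\Fc$, and let $T$ be as in Proposition \ref{prop peak}. Let $\chi'\in\supp E_\Fc$ be different from $\chi$. Choose $z=z^*\in\Zc(\gf)$ with $\chi(z)=0$ and $\chi'(z)=1$. Applying \eqref{sup} to $zT^n$ gives
$$|T(\chi')|^n\le2^{1-n}\sup_{\mathsf B_\Fc}|zT|\qquad(n\ge1).$$
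Therefore
\begin{equation}\label{gap}
|T|\le\tfrac12\ \text{ on }\supp E_\Fc\setminus\{\chi\}.
\end{equation}
Since $T$ is continuous and $T(\chi)=1$, the point $\chi$ is not an accumulation point of $\supp E_\Fc$. So $\Rc\cap\supp E_\Fc$ is discrete, and hence countable. As there are countably many $\Fc$ and the union of the $\Hc_\Fc$ is dense, (1) follows.

For (2), put $C=\{\zeta\in\C:|\zeta|\le\frac12\}\cup\{1\}$. By Lemma \ref{lemma boundary}, the boundary of the spectrum of $T$ on $L^1(Z)_\Fc$ lies in $C$. The complement of $C$ is connected, so the whole spectrum lies in $C$. By Runge's theorem there are polynomials $q_n$ which converge uniformly to $1$ near the point $1$, and uniformly to $0$ near the disc. Then $q_n(T)$ converges in the operator norm of $L^1(Z)_\Fc$ to an operator $\Pi$.

Let $\phi\in\Sc_\Fc$. On the one hand,
$$(q_n(T)\phi)^\Gamma\to(\Pi\phi)^\Gamma\qquad\text{in }L^1(Z_\Gamma).$$
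On the other hand, \eqref{diagonal} and \eqref{gap} give
$$(q_n(T)\phi)^\Gamma=\int q_n(T(\chi'))\,dE_\Fc(\chi')\,\phi^\Gamma\to E_\Gamma(\{\chi\})\phi^\Gamma\qquad\text{in }L^2(Z_\Gamma).$$
The two limits agree almost everywhere. The operator $\Pi$ does not depend on $\Gamma$, and the case $\Gamma=\{1\}$ shows that $\Pi\phi=E(\{\chi\})\phi$. This proves (2). The last assertions follow because $\Sc^\Gamma$ is dense in $L^2(Z_\Gamma)$.
\end{proof}

\section{Elliptic elements and discrete spectrum}

Theorem \ref{thm poincare} leaves open whether the Poincar\'e series vanish. We settle this by showing that elliptic elements force $E_\Gamma(\Rc)\neq0$.

We call $\xi\in\gf$ \emph{elliptic} if it is conjugate under $G$ to an element of $\kf$, and we write $\hf^\perp_{\rm ell}$ for the set of elliptic elements in $\hf^\perp$. If $\xi$ is elliptic, then $i\xi$ is conjugate under $\uG(\C)$ to a real element $\mu_\xi\in\jf^*$, which is unique up to $\W$. We extend $\W$-invariant polynomials on $\jf_\C^*$ to invariant polynomials on $\gf_\C^*$ by Chevalley's theorem.

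\begin{theorem}\label{thm elliptic}
Suppose that $\dim Z>0$ and that $\hf^\perp_{\rm ell}$ has non-empty interior in $\hf^\perp$. Then $\Sd(Z_\Gamma)$ is infinite for every discontinuous group $\Gamma$.

More precisely, for all $\xi$ in a dense open subset of that interior, there are $\lambda_n\in\jf_\C^*$ which represent elements of $\Sd(Z_\Gamma)\cap\Rc$ and satisfy $\lambda_n/n\to\mu_\xi$. In particular, the $L^2$-eigenvalues of $\Omega_\Gamma$ are unbounded above.
\end{theorem}

The proof uses the following lemma. Put
$$\mathcal N=\bigcup_{\bfr\in\Bc_Z}\W\cdot(\jf_Z^*\cap\bfr^\perp).$$

\begin{lemma}\label{lemma generic}
There is a $\W$-invariant polynomial $q$ which vanishes on $\mathcal N$ but does not vanish identically on $i\hf^\perp$.
\end{lemma}

\begin{proof}
The set $\mathcal N$ is a finite $\W$-stable union of subspaces of dimension less than $\dim\jf_Z^*$. So there is an invariant polynomial $q$ which vanishes on $\mathcal N$ but not on $\jf_Z^*$.

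Suppose that $q$ vanishes on $i\hf^\perp$, and hence on $\hf_\C^\perp$. Let $f\in\C[\uZ]$ be a highest weight vector of weight $\mu$, and choose $x\in\uZ(\C)$ with $f(x)\neq0$. The functional $Y\mapsto(L(Y)f)(x)/f(x)$ annihilates the isotropy algebra of $x$, so it is conjugate to an element of $\hf_\C^\perp$. It equals $\mu$ on $\jf$ and vanishes on the positive root spaces. Hence $q(\mu)=0$. The monoid of highest weights is Zariski dense in its span, so $q$ vanishes on $\jf_Z^*$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm elliptic}]
Let $\xi\neq0$ be in the interior of $\hf^\perp_{\rm ell}$, with $q(i\xi)\neq0$. Such elements form a dense open subset of the interior, and they satisfy $0\neq\mu_\xi\notin\mathcal N$.

Choose coordinates $y\in\gf/\hf$ centered at $z_0$, whose differential at $z_0$ is the identity. With $0\neq b\in C_c^\infty(\gf/\hf)$ put
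$$\phi_n(y)=b(\sqrt n\,y)\,e^{-in\xi(y)} .$$
For large $n$ these functions are supported in a neighborhood of $z_0$ that injects into $Z_\Gamma$. On such functions the matching map is isometric.

Let $z_1,\dots,z_l$ be homogeneous generators of $\C[\jf_\C^*]^\W$, of degrees $d_j>0$. The differential operator $L(z_j)$ has order at most $d_j$, and its symbol is given by the invariant polynomial $z_j$. On $\supp\phi_n$ we have $y=O(n^{-1/2})$, and each derivative of the amplitude costs a factor $n^{1/2}$. Hence
$$\|n^{-d_j}L(z_j)\phi_n-z_j(\mu_\xi)\phi_n\|_{L^2(Z)}=O(n^{-1/2})\,\|\phi_n\|_{L^2(Z)} .$$
Let $m_n$ be the probability measure $\|E_\Gamma(\cdot)\phi_n^\Gamma\|^2/\|\phi_n^\Gamma\|^2$ on $\Dh$, and let $\lambda_\chi$ denote any representative of $\chi$. By Theorem \ref{thm main},
$$\int_{\Dh}|z_j(\lambda_\chi/n)-z_j(\mu_\xi)|^2\ dm_n(\chi)\to0\qquad(1\le j\le l).$$
The map $(z_1,\dots,z_l)$ is proper, and its fibers are the $\W$-orbits. So there are $\delta_n\to0$ such that the sets
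$$N_n=\{\chi\in\Dh\mid\operatorname{dist}(\lambda_\chi/n,\W\mu_\xi)<\delta_n\}$$
satisfy $m_n(N_n)>0$ for all large $n$.

We claim that $N_n\subset\Rc$ for large $n$. Otherwise, along a subsequence, there are $\lambda_n\in\rho+\jf_{Z,\C}^*$ and a fixed $\bfr\in\Bc_Z$ with
$$\lambda_n/n\to\mu\in\W\mu_\xi,\qquad\re\big((\lambda_n)_\bfr,(\lambda_n)_\bfr\big)\le R^2 .$$
The limit $\mu$ is real and lies in $\jf_Z^*$. Dividing the inequality by $n^2$ gives $\mu_\bfr=0$. Thus $\mu_\xi\in\mathcal N$, a contradiction.

By Theorem \ref{thm poincare}(1), $N_n$ therefore contains an atom of $E_\Gamma$ for every large $n$. This provides the $\lambda_n$. The corresponding eigenvalues of $\Omega_\Gamma$ are asymptotic to $n^2(\mu_\xi,\mu_\xi)$.
\end{proof}

\section{Reductive and symmetric spaces}

We conclude by specializing to the setting of Kassel and Kobayashi. Suppose that $H$ is reductive and stable under the Cartan involution. Then $\kappa$ defines an invariant pseudo-Riemannian metric on $Z$, whose Laplace--Beltrami operator is $L(\Omega)$. Theorem \ref{thm main} gives:

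\begin{cor}
For every reductive homogeneous space $Z$ and every discontinuous group $\Gamma$, the pseudo-Riemannian Laplacian of $Z_\Gamma$ is essentially self-adjoint on $C_c^\infty(Z_\Gamma)$.
\end{cor}

If $H$ is also algebraic and $\uZ$ is spherical, in particular if $Z$ is symmetric, then $\D(Z)$ is commutative and finite over $L(\Zc(\gf))$, see \cite{Kn}. So Theorem \ref{thm main} and Corollary \ref{cor expansion} apply with $\D=\D(Z)$. Each eigenspace of $\Zc(\gf)$ in $L^2(Z_\Gamma)$ is then a finite sum of joint eigenspaces of $\D(Z)$.

\begin{cor}
Let $Z=G/H$ be a reductive symmetric space of positive dimension with $\rank G/H=\rank K/(K\cap H)$. For every discontinuous group $\Gamma$, the algebra $\D(Z)$ has infinitely many joint $L^2$-eigenvalues on $Z_\Gamma$.
\end{cor}

\begin{proof}
The rank condition provides a Cartan subspace $\tf$ of $\hf^\perp$ which is contained in $\kf$. The set $\Ad(H)\tf$ consists of elliptic elements and has non-empty interior in $\hf^\perp$. Apply Theorem \ref{thm elliptic}.
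\end{proof}

\begin{ex}
Let $Z=\SO(p+1,q)/\SO(p,q)$ with $p,q\ge1$. For $p=1$ this is anti-de Sitter space, up to the sign of the metric. With the usual normalization of $\kappa$, the eigenvalues of $\Omega$ on $L^2(Z)$ have the form $k(k+p+q-1)$ with $k\in\Z$, see \cite[Sect.~3]{Ko}.

Here $\jf_Z^*=\R e_1$ is a line, and $\Omega(\rho+se_1)=s(s+p+q-1)$. If this value is real and large, then $s$ is real and $|s|$ is large. So there is a constant $c=c(p,q)$ such that every $\chi\in\Dh$ with $\chi(\Omega)>c$ is remote.

By Theorems \ref{thm poincare} and \ref{thm elliptic}, for every discontinuous group $\Gamma\subset\SO(p+1,q)$ the spectrum of $\Omega_\Gamma$ in $(c,\infty)$ is an infinite set of eigenvalues of the form $k(k+p+q-1)$.
\end{ex}

\end{document}
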